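# The exact range of Bukh's product theorem, and simplices in the critical dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bukh proved that the maximal density of a measurable set in $\mathbb R^d$ avoiding finitely many distances is asymptotically multiplicative across widely separated scales. Castro-Silva extended this to simplices with at most $d$ vertices. We determine all finite configurations for which the product formula holds. For $d\ge3$ they are exactly the nondegenerate simplices, including those with $d+1$ vertices. For $d=2$ they are exactly the pairs. We also prove Bourgain's simplex theorem in the critical dimension for every $d\geq 2$. In particular, a measurable planar set of positive upper Banach density contains a congruent copy of every sufficiently large dilate of any nondegenerate triangle.

## 1. Introduction

Let $d\ge2$. A *configuration* is a finite subset of $\mathbb R^d$ with at least two points. A *simplex* is an affinely independent configuration. A set *avoids* a family $\mathcal P$ of configurations if it contains no congruent copy of a member of $\mathcal P$. Let $m(\mathcal P)$ be the supremum of the upper densities of measurable sets avoiding $\mathcal P$, and write $m(P)=m(\{P\})$. We identify a distance with a two-point configuration.

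### Previous results

Bukh [2] proved that
$$
m(t_1\mathcal P_1\cup\dots\cup t_k\mathcal P_k)\longrightarrow\prod_{i=1}^k m(\mathcal P_i)
\qquad\text{as all }t_i/t_{i+1}\to\infty \tag{1}
$$
when the $\mathcal P_i$ are finite sets of distances. The strongest extension to congruent configurations that I know is due to Castro-Silva [3, Theorem 4], who proved the product formula for simplices with **at most $d$ vertices**. He also noted that, by a theorem of Graham, it can fail for other configurations. In a different direction, Davies [6] recently transferred Bukh's result on distances to finite distance graphs for $d\ge4$.

The same restriction on the number of vertices occurs in Bourgain's theorem [1]: if $P$ is a simplex with at most $d$ vertices, then every measurable set of positive upper density in $\mathbb R^d$ contains a congruent copy of $tP$ for all large $t$. Whether $d+1$ vertices can be allowed is recorded as open in [10, §1.1], and I know of no solution even for triangles in the plane. Furstenberg–Katznelson–Weiss [9], for triangles, and Ziegler [14], in general, found such copies in arbitrarily small neighbourhoods of the set.

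### New results

**Theorem 1.** If $d\ge3$, then (1) holds for all finite families $\mathcal P_1,\dots,\mathcal P_k$ of simplices in $\mathbb R^d$, including simplices with $d+1$ vertices.

In every remaining case the formula fails, and the large configuration can be avoided at almost no cost.

**Theorem 2.** Let $P$ be an affinely dependent configuration in $\mathbb R^d$, or let $d=2$ and let $P$ be a triangle. For every $\varepsilon>0$ there is a finite set $D$ of distances such that
$$\liminf_{t\to\infty}m(\{tP\}\cup D)\ge(1-\varepsilon)\,m(D).$$

We have $m(D)>0$, and averaging over translates gives $m(P)\le1-1/|P|$. Together with Bukh's theorem, this gives a complete classification.

**Corollary.** The limit $m(\{tP\}\cup D)\to m(P)m(D)$ as $t\to\infty$ holds for every finite set $D$ of distances if and only if either $d\ge3$ and $P$ is a simplex, or $d=2$ and $|P|=2$.

Bukh suggested that avoiding a suitably nondegenerate triangle might be a "supersaturable" property. For congruent copies in the plane it never is, since supersaturable properties satisfy the product formula [2, Theorem 8]. Nevertheless, Bourgain's theorem does extend to planar triangles.

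**Theorem 3.** Let $d\ge2$, let $P\subset\mathbb R^d$ be any simplex, and let $\delta>0$. There is $N$ such that $m(\{t_1P,\dots,t_NP\})\le\delta$ whenever $t_i\ge2t_{i+1}>0$ for all $i<N$. Consequently, every measurable set of positive upper Banach density in $\mathbb R^d$ contains a congruent copy of $tP$ for all sufficiently large $t$.

The proofs use compactness and give no rates.

### The main estimate

Identify $\mathbb R^2$ with $\mathbb C$. From now on a *triangle* is a noncollinear triple $p=(p_1,p_2,p_3)$. Let $du=d\sigma(u)$ be the uniform probability measure on the unit circle $S^1$. For $w\in\mathbb C$ put
$$\Lambda_p^w(f_1,f_2,f_3)=\int_{\mathbb C}\int_{S^1}\prod_{j=1}^3f_j\big(z+(u+w)p_j\big)\,du\,dz .$$

**Theorem 4.** Fix $R>0$ and a compact set $\mathcal K$ of triangles. Then
$$\Lambda^w_p(f)-\Lambda^0_p(f)\to0\quad(w\to0),\qquad \Lambda^0_{(1+s)p}(f)-\Lambda^0_p(f)\to0\quad(s\to0),$$
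uniformly over $p\in\mathcal K$ and measurable $f=(f_1,f_2,f_3)$ with $|f_j|\le 1_{B(0,R)}$.

Sections 2–5 prove Theorem 4. A failure at a single frequency scale produces an exact measurable solution of a functional equation (§4). No such solution exists (§3). A telescoping argument then sums over all scales without needing a rate of decay (§5). Sections 6–8 prove Theorems 1–3.

Several ideas are borrowed. The reduction to local linear phases follows the strategy of Christ–Durcik–Roos [4], and dual functions are used as in Peluse–Prendiville [12]. Smoothing the kernel instead of the functions comes from Cook–Magyar–Pramanik [5]. The frequency decomposition is the one used for the bilinear Hilbert transform [11]. Weak* limits of avoiding sets are used in [2, 3].

## 2. Preliminaries

Write $\langle a,b\rangle=\operatorname{Re}(a\bar b)$ and $e(t)=e^{2\pi it}$. Implicit constants may depend on $R$ and $\mathcal K$.

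Let $G=\mathbb C\times S^1$ be the group of motions $g=(z,u)$, acting by $gy=z+uy$. The measure $dg=dz\,du$ is invariant under left and right translation. Let $R_j(t)\in G$ be the rotation through the angle $t$ about $p_j$. The form $\Lambda^w_p$ is unchanged by translating $p$, and it equals $\Lambda^0_p$ applied to the translates $f_j(\cdot+wp_j)$.

Put $c_j=\prod_{k\ne j}(\bar p_j-\bar p_k)^{-1}$. Then
$$\sum c_j=\sum c_j\bar p_j=0,\qquad\sum c_j\bar p_j^{\,2}=1. \tag{2}$$
The solutions of $\sum c_j\zeta_j=0$ are therefore the triples $\zeta_j=a+\eta\bar p_j$. Hence
$$\sum c_j\zeta_j=0\ \Longrightarrow\ \zeta_j-\zeta_k=\eta(\bar p_j-\bar p_k),\quad\text{where }\eta=\sum c_j\bar p_j\zeta_j. \tag{3}$$

**Lemma 5.** The following hold for $p\in\mathcal K$, and also after permuting the indices.

(a) $|\Lambda^w_p(f)|\lesssim\|f_1\|_2\|f_2\|_2\|f_3\|_2$.

(b) $|\Lambda^w_p(f)|\le\|f_1\|_\infty\|f_2\|_2\|f_3\|_2$, and for every $\rho>0$,
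$$|\Lambda^w_p(f)|\lesssim\|f_1\|_\infty\big(\rho\|f_2\|_1+\rho^{-1/2}\|f_2\|_2\big)\|f_3\|_2 .$$

(c) If $p^{(n)}\to p$, and $h_n\to h$, $k_n\to k$ weak* in $L^\infty(\mathbb C)$, then $h_n(gp_1^{(n)})k_n(gp_2^{(n)})\to h(gp_1)k(gp_2)$ weak* in $L^\infty(G)$.

*Proof.* In (a) and (b) we may take $w=0$, $p_1=0$ and $f_j\ge0$.

(a) This is a case of the nonlinear Loomis–Whitney inequality of Bennett, Carbery and Wright, and has a short proof. Cut $S^1$ into $O(1)$ arcs $I$ such that $(u,u')\mapsto up_2-u'p_3$ is injective on $I^2$ with Jacobian bounded below. This is possible because $p_3/p_2\notin\mathbb R$. Expanding the square and applying Cauchy–Schwarz gives
$$\Big\|\int_If_2(\cdot+up_2)f_3(\cdot+up_3)\,du\Big\|_2^2\le\int\!\!\int_{I^2}f_2(x+up_2)^2f_3(x+u'p_3)^2\,du\,du'\,dx\lesssim\|f_2\|_2^2\|f_3\|_2^2.$$

(b) The first bound is Cauchy–Schwarz. For the second, replace $f_1$ by $\|f_1\|_\infty$ and apply Plancherel. Use $|\hat f_2|\le\|f_2\|_1$ for $|\xi|\le\rho$, and $|\hat\sigma(\xi)|\lesssim|\xi|^{-1/2}$ elsewhere.

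(c) Substitute $x=gp_1^{(n)}$ and put $q_n=p_2^{(n)}-p_1^{(n)}$. By density it suffices to test against $\phi(x)u^l$ with $\phi\in C_c(\mathbb C)$ and $l\in\mathbb Z$. We may then cut $k_n$ off to a fixed disc. The Fourier transform of $\int k_n(\cdot+uq_n)u^l\,du$ is
$$\hat k_n(\xi)\int e(\langle\xi,uq_n\rangle)u^l\,du.$$
Both factors converge pointwise and boundedly. The first is bounded in $L^2$, and the second is $O_l(|\xi|^{-1/2})$. So the product converges in $L^2$ norm, and we can pair with the weakly convergent sequence $\phi h_n$. ∎

## 3. A rigidity theorem

**Proposition 6.** Let $p$ be a triangle and let $\zeta_1,\zeta_2,\zeta_3:\mathbb C\to\mathbb C$ be Borel. Let $E$ be the set of $g=(z,u)\in G$ for which there is a real number $r(g)\ne0$ with
$$\zeta_j(gp_j)-\zeta_k(gp_k)=r(g)\,u\,(\bar p_j-\bar p_k)\qquad\text{for all }j,k. \tag{4}$$
Then $E$ has measure zero.

We first need a measurable form of infinitesimal rigidity.

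**Lemma 7.** Let $\Gamma\subset\mathbb C\setminus\{0\}$ have positive measure and be invariant under multiplication by nonzero reals. Let $Y_n:\mathbb C\to\mathbb C$ be measurable, and suppose that, for an even real function $\Phi$,
$$\operatorname{Re}\frac{Y_n(v+h)-Y_n(v)}h\to\Phi(h)\qquad\text{for a.e. }(v,h)\in\mathbb C\times\Gamma. \tag{5}$$
Then there are $a_n\in\mathbb C$ and $\tau_n\in\mathbb R$ such that $Y_n(v)-a_n-i\tau_nv$ converges a.e. to a real-affine function.

*Proof.* Call a pair $(v,v+h)$ *good* if $h\in\Gamma$ and the convergence in (5) holds there. Call $v$ *regular* if $(v,v+h)$ is good for a.e. $h\in\Gamma$. Almost every point is regular, so there is a good pair $(v_0,v_1)$ of regular points.

Subtracting $a_n+i\tau_nv$ does not affect (5). We may thus arrange that $Y_n(v_0)=0$ and that $Y_n(v_1)/(v_1-v_0)$ is real. Let $K$ be the set on which $Y_n$ converges. Then $v_0,v_1\in K$.

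If $v$ forms good pairs with two points of $K$ and is not collinear with them, then two independent components of $Y_n(v)$ converge, so $v\in K$. The directions from $v_0$ and $v_1$ are coordinates off the line $v_0v_1$, and almost every pair of directions occurs. Hence $(v_0+\Gamma)\cap(v_1+\Gamma)$ has positive measure, and so does $K$.

The set $O=\{v:|(v+\Gamma)\cap K|>0\}$ is therefore nonempty. It is open, and its regular points lie in $K$. If $v\in O$ and $h$ is a density point of $\Gamma$, then $v$ is a density point of both $K$ and $v+h+\Gamma$, so $v+h\in O$. The density points of $\Gamma$ include two punctured lines through $0$. Thus $O=\mathbb C$, and $Y_n$ converges a.e. to some function $Y$.

Suppose next that a measurable function $Z$ satisfies $\operatorname{Re}\big((Z(v+h)-Z(v))/h\big)=0$ a.e. on $\mathbb C\times\Gamma$. Applying the convergence just proved to the sequence $nZ$ and dividing by $n$ shows that $Z(v)=a+i\tau v$ a.e., with $\tau$ real.

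This applies to $Z=Y(\cdot+k)-Y$ for each $k\in\mathbb C$, so $Y(v+k)-Y(v)=a(k)+i\tau(k)v$ for a.e. $v$. Computing a second difference in both orders gives $\tau(k)k'=\tau(k')k$ for all $k,k'$. Hence $\tau=0$. The function $a$ is additive and measurable, hence real-linear, and $Y$ is affine a.e. ∎

*Proof of Proposition 6.* The set $E$ and the function $r$ are Borel. Suppose $|E|>0$. We shall repeatedly replace $E$ by a Borel subset of positive measure.

**Step 1: we may assume that the $\zeta_j$ are $C^1$.** Label the triangle so that the angles at $p_1$ and $p_2$ are acute. Translate it so that $p_1=0$, and extend $r$ by zero outside $E$. Put
$$\omega_{jk}=\frac{p_j-p_k}{\bar p_j-\bar p_k},\qquad E_x=\{u:(x,u)\in E\}.$$

By Lebesgue differentiation and Fubini, almost every $x$ has the following two properties. The function $\zeta_1$ is approximately continuous at $x$. Moreover, $r(x+sv,u)\to r(x,u)$ locally in measure in $(v,u)$ as $s\downarrow0$. Fix such an $x$ with $|E_x|>0$. We show that $\zeta_1$ is approximately differentiable at $x$.

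Choose $U\subset E_x$ of positive measure inside an open half-circle. Put $Z_s(v)=\zeta_1(x+sv)/s$. For $k\in\{2,3\}$, $u\in U$ and real $t\ne0$, set $h=-itup_k$ and $\theta=\arcsin(st/2)$. The motions
$$g=(x+sv,\,ue^{-i\theta}),\qquad g'=(x+s(v+h),\,ue^{i\theta})$$
satisfy $gp_k=g'p_k$. If both lie in $E$, subtracting the two instances of (4) gives
$$\operatorname{Re}\Big(\omega_{1k}\frac{Z_s(v+h)-Z_s(v)}h\Big)=\operatorname{Re}\frac{r(g')e^{i\theta}-r(g)e^{-i\theta}}{2i\sin\theta}=\frac{r(g)+r(g')}2. \tag{6}$$
As $s\downarrow0$, both $r(g)$ and $r(g')$ tend to $r(x,u)\ne0$ locally in measure in $(v,t,u)$. In particular, $g,g'\in E$ outside a set whose measure locally tends to zero. So the left side of (6) tends to $\Phi_k(h):=r(x,u)$ locally in measure on $\mathbb C\times\Gamma_k$, where $\Gamma_k=\{-itup_k:t\ne0,\ u\in U\}$.

Given $s_n\downarrow0$, pass to a subsequence along which this convergence holds a.e. By Lemma 7, for $k=2,3$ there are $a_{k,n}\in\mathbb C$ and $\tau_{k,n}\in\mathbb R$ such that
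$$Z_{s_n}(v)-a_{k,n}-i\tau_{k,n}\bar\omega_{1k}v$$
converges a.e. to an affine function. Hence $\tau_{2,n}\bar\omega_{12}-\tau_{3,n}\bar\omega_{13}$ converges. The angle at $p_1$ is acute, so $\omega_{12}/\omega_{13}\notin\mathbb R$, and both sequences $\tau_{k,n}$ converge. Therefore
$$Z_{s_n}(v)-Z_{s_n}(v')\to L(v-v')\quad\text{a.e.},$$
where $L$ is real-linear and $\operatorname{Re}(\omega_{1k}Lh/h)=\Phi_k(h)$ a.e. on $\Gamma_k$ for $k=2,3$.

These conditions determine $L$. Indeed, the difference $h\mapsto\alpha h+\beta\bar h$ of two solutions satisfies $\operatorname{Re}(\omega_{1k}\alpha)+\operatorname{Re}(\omega_{1k}\beta\bar h/h)=0$ in infinitely many directions for each $k$. This forces $\beta=0$ and then $\alpha=0$. Consequently $Z_s(v)-Z_s(v')\to L(v-v')$ locally in measure as $s\downarrow0$, without passing to a subsequence.

Let $b(s)$ be a coordinatewise median of $\zeta_1(x+y)-Ly$ on $|y|<s$. Then $\zeta_1(x+y)-Ly=b(s)+o(s)$ on that disc, outside a set of measure $o(s^2)$. Thus $b(s)-b(s/2)=o(s)$. Approximate continuity gives $b(s)\to\zeta_1(x)$, and summing gives $b(s)=\zeta_1(x)+o(s)$. This proves approximate differentiability at $x$.

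Whitney's theorem [7, 3.1.16] says that a function which is approximately differentiable a.e. on a measurable set agrees there with a $C^1$ function outside a set of arbitrarily small measure. Shrinking $E$, we may therefore assume that $\zeta_1$ is $C^1$. The same argument applies to $\zeta_2$.

By (4), $r$ and $g\mapsto\zeta_3(gp_3)$ now agree on $E$ with $C^1$ functions on $G$. Use coordinates $(gp_3,u)$ on $G$, and discard the points of $E$ whose fibre over $gp_3$ is null. Some slice $u=u_0$ of the remaining set has positive planar measure. On that slice $\zeta_3$ agrees with a $C^1$ function, and the part of $E$ lying over it has positive measure. So we may assume that $\zeta_3$ is $C^1$ too. From now on $r$ denotes the $C^1$ extension.

**Step 2: a linear transport equation.** Define $X_jF(g)=\frac d{dt}F(gR_j(t))|_{t=0}$ and $\rho_j=X_jr$. We have $X_ju=iu$ and $X_j(gp_k)=iu(p_k-p_j)$.

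By Fubini, almost every point $g$ of a measurable subset of $G$ is an accumulation point of that subset along each curve $t\mapsto gR_j(t)$. Identities valid on the subset can therefore be differentiated along these curves at almost all of its points.

Write the derivative of $\zeta_k$ at $gp_k$ as $h\mapsto\alpha_kh+\beta_k\bar h$. Applying $X_j$ to (4) and discarding a null set, we get
$$r-i\rho_j=\alpha_k\omega_{jk}-\beta_k\bar u^2\qquad\text{on }E,\text{ for }j\ne k. \tag{7}$$
Let $(k,j,l)$ be a cyclic permutation of $(1,2,3)$, and define
$$\gamma_k=\frac{\omega_{jk}+\omega_{lk}}{2i(\omega_{jk}-\omega_{lk})},\qquad Q_k=\rho_j-\rho_l,\qquad W_k=r-\gamma_kQ_k-\frac i2(\rho_j+\rho_l).$$
The constant $\gamma_k$ is real, because $\omega_{jk}$ and $\omega_{lk}$ are distinct and of modulus one. Subtracting and averaging the two equations (7) for this $k$ gives
$$-iQ_k=\alpha_k(\omega_{jk}-\omega_{lk}),\qquad W_k=-\beta_k\bar u^2 .$$
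The numbers $\alpha_k,\beta_k$ depend only on $gp_k$. So whenever $g$ and $gR_k(t)$ both lie in $E$,
$$Q_k(gR_k(t))=Q_k(g),\qquad W_k(gR_k(t))=e^{-2it}W_k(g). \tag{8}$$
Differentiating $r=\gamma_kQ_k+\operatorname{Re}W_k$ along this curve gives $\rho_k=2\operatorname{Im}W_k=-(\rho_j+\rho_l)$ a.e. on $E$.

After discarding another null set, $S=(r,\rho_1,\rho_2,\rho_3)$ therefore maps $E$ into
$$H=\{(r,\rho_1,\rho_2,\rho_3)\in\mathbb R^4:\rho_1+\rho_2+\rho_3=0\}.$$
For each $k$, the pair $(Q_k,W_k)\in\mathbb R\times\mathbb C$ is a linear coordinate system on $H$. So (8) says that $S(gR_k(t))=e^{tM_k}S(g)$, where $M_k:H\to H$ is the fixed linear map $(Q_k,W_k)\mapsto(0,-2iW_k)$.

**Step 3: passage to an analytic solution.** The three infinitesimal rotations are linearly independent, since their centres are not collinear. Thus $(t_1,t_2,t_3)\mapsto g_0R_1(t_1)R_2(t_2)R_3(t_3)$ maps a small cube analytically and diffeomorphically onto a connected neighbourhood $\mathcal O$ of $g_0$.

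By continuity of right translation in $L^1$ and Fubini, we can choose $g_0\in E$ so that the three points
$$g_0R_1(t_1),\qquad g_0R_1(t_1)R_2(t_2),\qquad g_0R_1(t_1)R_2(t_2)R_3(t_3)$$
lie in $E$ for a set of $(t_1,t_2,t_3)$ of positive measure in that cube. Hence $S$ agrees, on a set $E'\subset E\cap\mathcal O$ of positive measure, with the real-analytic function
$$\tilde S=e^{t_3M_3}e^{t_2M_2}e^{t_1M_1}S(g_0):\mathcal O\to H.$$
By (8), $X_k\tilde S=M_k\tilde S$ a.e. on $E'$ for each $k$. By analyticity this holds throughout $\mathcal O$. Dropping the tildes, we have on $\mathcal O$
$$X_kr=\rho_k,\qquad (X_1+X_2+X_3)r=0,\qquad X_1Q_1=0,\qquad X_1W_1=-2iW_1. \tag{9}$$

**Step 4: the analytic solution vanishes.** Choose the origin at the centroid of $p$. In coordinates $g=(z,e^{i\theta})$, the field $X_j$ is $\partial_\theta$ minus the derivative in $z$ in the direction $iup_j$. So $X_1+X_2+X_3=3\partial_\theta$, and locally $r=\varphi(z)$.

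With $q=p_3-p_2$ we get $Q_1=\langle\nabla\varphi,iuq\rangle$, and hence
$$0=X_1Q_1=-\langle\nabla\varphi,uq\rangle-\nabla^2\varphi\,(iup_1,iuq).$$
For fixed $z$ this is a trigonometric polynomial in $\theta$ vanishing on an interval. Its part that is odd in $u$ must vanish, so $\nabla\varphi=0$.

Thus $r$ is constant on $\mathcal O$, all $\rho_k$ vanish, and $W_1=r$. The last equation in (9) now gives $r=0$. This contradicts $r\ne0$ on $E'$. ∎

## 4. One frequency scale

**Proposition 8.** Fix $R$, $W$ and $\mathcal K$. As $\lambda\to\infty$,
$$\Lambda_p^{w/\lambda}(f)-\Lambda_p^0(f)\to0$$
uniformly over $p\in\mathcal K$, $|w|\le W$, and $\lambda$-Lipschitz functions $f_j$ with $|f_j|\le1_{B(0,R)}$.

In this section we fix sequences $\lambda=\lambda_n\to\infty$ and $p=p^{(n)}\in\mathcal K$, and usually suppress $n$. Implicit constants are independent of $n$.

A sequence of functions is *tame* if its members are uniformly bounded, supported in a fixed disc, and $O(\lambda)$-Lipschitz. A tame sequence $\chi$ is a *wave* if there are uniformly bounded Borel functions $\xi:\mathbb C\to\mathbb C$, called its frequency, with the following property. For each continuous $b:\mathbb C\to\mathbb C$, the function $\chi^b(y)=\chi(y)b(\xi(y))$ satisfies
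$$\chi^b(y+v/\lambda)=e(\langle\xi(y),v\rangle)\chi^b(y)+o(1), \tag{10}$$
uniformly for $y\in\mathbb C$ and bounded $v$. The complex conjugate of a wave is a wave.

**Lemma 9.** If $f_1,f_2,f_3$ are tame and $|\Lambda^0_p(f)|\gtrsim1$, then there is a wave $\chi$ with $|\int f_1\chi|\gtrsim1$ for large $n$.

*Proof.* Take $p_1=0$ and put
$$M=\lambda^{1/20},\qquad \ell=M/\lambda,\qquad T=M^5/\lambda.$$
Let $s$ be the difference of two independent uniform variables on $[0,\ell]$, and let $t$ be uniform on $[0,T]$. Write $F_{j,s}(g)=f_j(gR_2(s)p_j)\overline{f_j(gp_j)}$.

The function $f_2(gp_2)$ is invariant under right translation by $R_2$. Averaging over such translations and applying Cauchy–Schwarz gives
$$1\lesssim\mathbb E_s\int F_{1,s}F_{3,s}\,dg.$$
The point $R_2(s)p_3$ lies within $O(\ell)$ of $p_3$, so $F_{3,s}(gR_3(t))=F_{3,s}(g)+O(\lambda\ell T)$. This error tends to zero. Averaging over $t$ and applying Cauchy–Schwarz again gives
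$$1\lesssim\mathbb E_s\int\big|\mathbb E_tF_{1,s}(gR_3(t))\big|^2dg .$$
Put $d_h(x)=f_1(x+h)\overline{f_1(x)}$. Linearising the rotations costs $O(\lambda T^2)=o(1)$, so
$$1\lesssim\mathbb E_{s,u}\big\|\mathbb E_t\,d_{-isup_2}(\cdot-itup_3)\big\|_2^2 .$$

Let $\theta$ be uniform on $[0,M^{-2}]$. Replacing $u$ by $ue^{-i\theta}$ in the subscript of $d$ costs $O(\lambda\ell M^{-2})=o(1)$. Make this replacement, substitute $u\mapsto ue^{i\theta}$, and apply Plancherel:
$$1\lesssim\mathbb E_{s,u}\int|\hat d_{-isup_2}(\xi)|^2\;\mathbb E_\theta\big|\mathbb E_t\,e(t\langle\xi,iue^{i\theta}p_3\rangle)\big|^2\,d\xi .$$
The last expectation is at most $1$. It is also
$$\lesssim M^2\int_0^{2\pi}\min\big(1,(T|\xi||\cos\theta|)^{-2}\big)\,d\theta\lesssim\frac{M^2}{T|\xi|},$$
which is $O(1/M)$ for $|\xi|\ge\lambda/M^2$.

The random variable $h=-isup_2/\ell$ lies in a fixed disc $B$ and has density $O(1/|h|)$. Since $\|d_{\ell h}\|_2\lesssim1$, we may discard a small fixed neighbourhood of $h=0$. We obtain
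$$\int_B\int_{|\xi|\le\lambda/M^2}|\hat d_{\ell h}(\xi)|^2\,d\xi\,dh\gtrsim1. \tag{11}$$

Fix a smooth $\gamma\ge0$, compactly supported in an open square of side $L$ centred at $0$, and equal to $1$ on a sufficiently large disc. Then $\gamma_h=\gamma(\cdot+h)\gamma$ has Fourier transform bounded away from zero near the origin, uniformly for $h\in B$. Define
$$V(x,\vartheta)=\int f_1(x+\ell v)\gamma(v)e(-\langle\vartheta,v\rangle)\,dv .$$
Two applications of Plancherel, followed by (11), give
$$\iint|V|^4\,d\vartheta\,dx=\iint|\hat d_{\ell h}(\xi)|^2|\hat\gamma_h(\ell\xi)|^2\,d\xi\,dh\gtrsim1 .$$
Since $|V|\lesssim1$ and $\int|V(x,\vartheta)|^2d\vartheta\lesssim1$, it follows that $\int\sup_\vartheta|V(x,\vartheta)|\,dx\gtrsim1$.

The function $V$ vanishes for $x$ outside a fixed disc. So some translate of the lattice $L\ell\mathbb Z^2$ contains a set $X$ of $\gtrsim\ell^{-2}$ points $x$, each having a $\vartheta_x$ with $|V(x,\vartheta_x)|\gtrsim1$. Integration by parts gives $|V(x,\vartheta)|\lesssim M/|\vartheta|$, so $|\vartheta_x|\lesssim M$. Choose unimodular $a_x$ with $a_xV(x,\vartheta_x)>0$, and set
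$$\chi(y)=\sum_{x\in X}a_x\,\gamma\Big(\frac{y-x}\ell\Big)\,e\Big(-\frac{\langle\vartheta_x,y-x\rangle}\ell\Big).$$
Then $\int f_1\chi\gtrsim1$. The summands are supported in disjoint squares, so $\chi$ is tame.

Let $\xi=-\vartheta_x/M$ on the square belonging to $x$, and $\xi=0$ elsewhere. A shift by $v/\lambda$ changes each cutoff by $O(|v|/M)$. This proves (10). ∎

*Proof of Proposition 8.* Suppose it fails. Then there are sequences as above, with $p^{(n)}$ and $w_n$ convergent, for which $\mathcal T=\Lambda_p^{w/\lambda}-\Lambda^0_p$ satisfies $|\mathcal T(f_1,f_2,f_3)|\gtrsim1$ with tame $f_j$.

**Replacing the functions by waves.** Write $\mathcal T(\,\cdot\,,f_2,f_3)$ as integration against a function $\mathcal D$. This function is a difference of averages of products of translates of $f_2$ and $f_3$, so it is tame. By Cauchy–Schwarz,
$$\mathcal T(\bar{\mathcal D},f_2,f_3)=\|\mathcal D\|_2^2\gtrsim1.$$
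Hence $|\Lambda^0_p(\bar{\mathcal D},f_2',f_3')|\gtrsim1$ for suitable tame translates $f_2',f_3'$ of $f_2,f_3$. Lemma 9 gives a wave $\chi_1$ with $|\mathcal T(\chi_1,f_2,f_3)|=|\int\mathcal D\chi_1|\gtrsim1$. Repeating this in the other two positions gives waves $\chi_j$, with frequencies $\xi_{j,n}$, such that
$$|\mathcal T(\chi_1,\chi_2,\chi_3)|\gtrsim1. \tag{12}$$

**Passing to the limit.** From now on $p$ and $w$ denote the limits of $p^{(n)}$ and $w_n$, and $c_j$ refers to this $p$. Put $\zeta_{j,n}=\xi_{j,n}/c_j$. Let $\nu_n$ and $\nu_n'$ be the images of $dg$ and of $\prod_j\chi_j(gp_j^{(n)})\,dg$ under the map
$$g\mapsto\big(g,(\zeta_{j,n}(gp_j^{(n)}))_{j=1}^3\big)\in G\times\mathbb C^3.$$
Along a subsequence they converge vaguely to measures $\nu$ and $\nu'$. The $G$-marginal of $\nu$ is $dg$, and $|\nu'|\lesssim\nu$. The $\nu_n'$ are supported in a fixed compact set.

On $G\times\mathbb C^3$ put $\Sigma=\sum c_j\zeta_j$ and $\eta=\sum c_j\bar p_j\zeta_j$. By (10) and (12),
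$$\int\big(e(\langle\eta,w\rangle)-1\big)\,d\nu'\ne0. \tag{13}$$
Take $\phi\in C_c(G)$ and continuous functions $b_j$. In $\int\phi(g)\prod_j\chi_j^{b_j}(gp_j^{(n)})\,dg$ make the measure-preserving substitution $(z,u)\mapsto(z+v/\lambda,ue^{i\theta/\lambda})$. By (10) and Stone–Weierstrass,
$$\big(e(\langle\Sigma,v\rangle+\theta\langle\eta,iu\rangle)-1\big)\,\nu'=0\qquad(v\in\mathbb C,\ \theta\in\mathbb R).$$
So $\nu'$ is carried by $\{\Sigma=0,\ \eta\in\mathbb Ru\}$. By (13) and (3), $\nu$ gives positive measure to
$$\mathcal V=\big\{(g,\zeta):\ \text{for some real }r\ne0,\ \ \zeta_j-\zeta_k=ru(\bar p_j-\bar p_k)\text{ for all }j,k\big\}.$$

**Extracting an exact solution.** Pass to a further subsequence along which each $\zeta_{j,n}$ generates a Young measure. This is a Borel family $(\mu_{j,x})_{x\in\mathbb C}$ of probability measures such that $b(\zeta_{j,n}(x))\to\int b\,d\mu_{j,x}$ weak* for every continuous $b$. By Lemma 5(c), for $j\ne k$ the $(g,\zeta_j,\zeta_k)$-marginal of $\nu$ is
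$$dg\;d\mu_{j,gp_j}(\zeta_j)\;d\mu_{k,gp_k}(\zeta_k). \tag{14}$$

A finite nonatomic measure on the plane gives positive mass to at most countably many lines. Fix $x=gp_j$. For all but countably many $u$, the nonatomic part of $\mu_{j,x}$ therefore vanishes on every line with direction $u(\bar p_j-\bar p_k)$. On $\mathcal V$, the point $\zeta_j$ lies on the line through $\zeta_k$ in this direction. By (14) and Fubini, $\zeta_j$ is an atom of $\mu_{j,gp_j}$ at $\nu$-almost every point of $\mathcal V$. This holds for each $j$.

The set $\{(x,\zeta):\mu_{j,x}(\{\zeta\})>0\}$ is Borel and has countable sections. By the Lusin–Novikov theorem it is covered by countably many graphs of Borel functions. Some choice of one such function for each $j$ therefore satisfies (4), with $r\neq0$, on a set of $g$ of positive measure. This contradicts Proposition 6. ∎

## 5. All scales: proof of Theorem 4

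For a kernel $k$ write $k_\lambda=\lambda^2k(\lambda\,\cdot)$. Fix a radial Schwartz function $\phi$ with $\hat\phi=1$ on $|\eta|\le1$ and $\hat\phi=0$ on $|\eta|\ge2$. Put $\psi=\phi_2-\phi$ and
$$\Delta_\lambda(f)=\int\psi_\lambda(w)\Lambda_p^w(f)\,dw .$$
This form inherits the bounds in Lemma 5(a) and (b).

**Lemma 10.** For every $C_0$ there is a function $\alpha(\lambda)$, tending to $0$ as $\lambda\to\infty$, with the following property. If $p\in\mathcal K$, $\zeta_0\in\mathbb C$, and each $f_j\in L^2$ has Fourier support in $c_j\cdot B(\zeta_0,C_0\lambda)$, then
$$|\Delta_\lambda(f)|\le\alpha(\lambda)\|f_1\|_\infty\|f_2\|_2\|f_3\|_2 .$$
The same holds after permuting the indices.

*Proof.* By (2), multiplying each $f_j$ by $e(-\langle c_j\zeta_0,\cdot\rangle)$ does not change $\Lambda^w_p(f)$. So we may assume $\zeta_0=0$. Then $f_j=k_\lambda*f_j$ for a fixed Schwartz function $k$.

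Approximate $k$ in $L^1$ by a smooth compactly supported function. Then use $\int\psi=0$ and discard the tail of $\psi$. By Lemma 5(b), it suffices to show, for fixed $W$ and $k\in C_c^\infty$, that
$$f\mapsto(\Lambda^{w/\lambda}_p-\Lambda^0_p)(k_\lambda*f_1,\,k_\lambda*f_2,\,k_\lambda*f_3)$$
has norm $o(1)$ on $L^\infty\times L^2\times L^2$, uniformly for $|w|\le W$.

Cut the functions into pieces supported in unit squares. Each piece interacts with $O(1)$ others. By translation invariance and Cauchy–Schwarz, we may thus assume that the $f_j$ are supported in a fixed disc. Normalise their respective norms to be $1$.

The parts of $f_2$ and $f_3$ exceeding $H$ in modulus have $L^1$ norm at most $1/H$. By Lemma 5(b) with $\rho=H^{2/3}$, they contribute $O(H^{-1/3})$. After convolution with $k_\lambda$, the remaining functions are bounded by $O(H)$ and are $O(H\lambda)$-Lipschitz. For fixed $H$ they contribute $o(1)$, by Proposition 8. Now let $H\to\infty$. ∎

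Suppose $|f_j|\le1_{B(0,R)}$, and let $\lambda$ and $K$ range over powers of two. We claim that
$$\sum_{\lambda\ge K}|\Delta_\lambda(f)|\lesssim\sup_{\lambda\ge K}\alpha(\lambda)^{1/2}. \tag{15}$$

Define a measure on $\mathbb C$ by $\mu(S)=\sum_j\int_{c_jS}|\hat f_j|^2$. Its total mass is $O(1)$. Fix $\kappa>0$ smaller than one tenth of every side length occurring in $\mathcal K$.

For each $\lambda$, take a partition of unity by lattice translates of one rescaled smooth bump, subordinate to boundedly overlapping discs $B$ of radius $\kappa\lambda$. Applying it in the variable $\xi/c_j$ gives $f_j=\sum_Bf_{j,B}$ in $L^2$, where
$$\operatorname{supp}\hat f_{j,B}\subset c_jB,\qquad\|f_{j,B}\|_\infty\lesssim1,\qquad\|f_{j,B}\|_2^2\le\mu(B).$$

On the Fourier side, $\Delta_\lambda$ integrates $\prod\hat f_j(\xi_j)$ over $\sum\xi_j=0$ against $\hat\sigma(\eta)\hat\psi(\eta/\lambda)$, where $\eta=\sum\bar p_j\xi_j$. This multiplier vanishes unless $\lambda\le|\eta|\le4\lambda$. By (3), a triple $(B_1,B_2,B_3)$ can contribute only if the concentric doubles $2B_j$ are pairwise disjoint and lie within $O(\lambda)$ of one another. In particular, each disc belongs to $O(1)$ contributing triples.

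For such a triple, let $\mu^*=\mu(2B_i)$ be the largest of the three numbers $\mu(2B_j)$. Apply Lemma 10 with the $L^\infty$ norm in position $i$, and take the geometric mean with the bound of Lemma 5(a). This gives
$$|\Delta_\lambda(f_{1,B_1},f_{2,B_2},f_{3,B_3})|\lesssim\alpha(\lambda)^{1/2}(\mu^*)^{1/4}\sum_{j\ne i}\mu(B_j). \tag{16}$$

Put $N_\zeta(t)=\mu(B(\zeta,t))$. If $\zeta\in B_j$ with $j\ne i$, then for a fixed integer $J$,
$$N_\zeta(\kappa\lambda)\le\mu^*,\qquad N_\zeta(2^J\kappa\lambda)\ge N_\zeta(\kappa\lambda)+\mu^*.$$
It follows that
$$(2^{1/4}-1)(\mu^*)^{1/4}\le N_\zeta(2^J\kappa\lambda)^{1/4}-N_\zeta(\kappa\lambda)^{1/4}.$$
Summing (16) over the contributing triples, we obtain
$$|\Delta_\lambda(f)|\lesssim\alpha(\lambda)^{1/2}\int\Big(N_\zeta(2^J\kappa\lambda)^{1/4}-N_\zeta(\kappa\lambda)^{1/4}\Big)\,d\mu(\zeta).$$
The integrands are nonnegative, and their sum over $\lambda$ telescopes to at most $J\mu(\mathbb C)^{1/4}$. This proves (15).

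Let $F(y)=\int\prod_jf_j(z+yp_j)\,dz$. This function is continuous and bounded by $\pi R^2$. By (15),
$$\Lambda^0_p(f)-\int F(y)(\sigma*\phi_K)(y)\,dy=\sum_{\lambda\ge K}\Delta_\lambda(f)\longrightarrow0\qquad(K\to\infty),$$
uniformly in $f$ and $p$. After enlarging $R$ and $\mathcal K$ slightly, the same approximation applies to $\Lambda^w_p(f)$ and $\Lambda^0_{(1+s)p}(f)$, with $F(y)$ replaced by $F(y+w)$ and $F((1+s)y)$. For fixed $K$, translations and dilations act continuously on $\sigma*\phi_K$ in $L^1$. Theorem 4 follows. ∎

## 6. Simplices in dimension at least three

For a configuration $P=\{p_0,\dots,p_k\}\subset\mathbb R^d$ put
$$I_P(f_0,\dots,f_k)=\int_{O(d)}\int_{\mathbb R^d}\prod_jf_j(x+Up_j)\,dx\,dU,$$
where $dU$ is Haar probability measure.

**Proposition 11.** Let $d\ge3$ and let $P$ be a simplex. If $|f_{j,n}|\le1_{B(0,R)}$ and $f_{j,n}\to f_j$ weak* for each $j$, then $I_P(f_{0,n},\dots,f_{k,n})\to I_P(f_0,\dots,f_k)$.

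*Proof.* By adding vertices, with indicators of large balls as their functions, we may assume $k=d$.

**Planar deformations.** Let $\pi$ be a partition of the vertices into three nonempty parts. The differences within the parts span a space of dimension $d-2$. Let $V_\pi$ be its orthogonal complement, and let $\Pi_\pi$ be the orthogonal projection onto $V_\pi$. The three parts project to the vertices of a triangle $q=(q_1,q_2,q_3)$ in $V_\pi\cong\mathbb C$.

Put $P^s=(\mathrm{Id}+s\Pi_\pi)P$. Averaging over rotations of $V_\pi$ gives
$$I_{P^s}(f)=\int_{O(d)}\int_{V_\pi^\perp}\Lambda^0_{(1+s)q}(h_1,h_2,h_3)\,dy\,dU,$$
where
$$h_a(z)=\prod_{p_j\text{ in part }a}f_j\big(U(y+z+p_j-q_a)\big).$$
The $h_a$ do not depend on $s$, are supported in $|z|\le R$, and vanish for $y$ outside a bounded set. By Theorem 4,
$$I_{P^s}(f)-I_P(f)\to0\qquad(s\to0), \tag{17}$$
uniformly over $|f_j|\le1_{B(0,R)}$ and over $P$ in a compact set of simplices.

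**The projections $\Pi_\pi$ span the symmetric matrices.** Let $B$ be a symmetric bilinear form whose trace on every $V_\pi$ is zero. Partition the vertices into four nonempty parts, and let $W$ be the three-dimensional space orthogonal to the differences within the parts. Then $P$ projects to a nondegenerate tetrahedron in $W$.

Merging two of the parts gives a plane $V_\pi=W\cap v^\perp$, where $v$ is the corresponding edge vector of the tetrahedron. Hence $B(v,v)=\operatorname{tr}(B|_W)|v|^2$ for all six edges. By polarisation, $B|_W$ is $\operatorname{tr}(B|_W)$ times the inner product. Taking traces gives $\operatorname{tr}(B|_W)=3\operatorname{tr}(B|_W)$, so $B|_W=0$.

Let $n_j$ be a normal to the facet opposite $p_j$. Since $d+1\ge4$, any two vertices $p_i,p_j$ are singleton parts in some partition into four parts, and then $n_i,n_j\in W$. So $B(n_i,n_j)=0$ for all $i,j$. The normals span $\mathbb R^d$, so $B=0$.

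**Conclusion.** Apply the planar deformations one after another, with one parameter $s_\pi$ for each $\pi$, and then apply an orthogonal map. The result is $LP$, where the matrix $L$ depends smoothly on the parameters. At the identity, the image of the derivative contains every $\Pi_\pi$ and every skew-symmetric matrix, so the derivative is surjective.

Every $L$ near $\mathrm{Id}$ therefore arises with small parameters $s_\pi$. Orthogonal maps do not change $I_P$. By (17), $I_{LP}(f)\to I_P(f)$ as $L\to\mathrm{Id}$, uniformly in $f$.

Thus $I_P$ is a uniform limit of forms $\int I_{LP}\,\varphi(L)\,dL$, where $\varphi$ is a bounded probability density on matrices, supported near $\mathrm{Id}$. The map $(x,L)\mapsto(x+Lp_j)_{j=0}^d$ is a linear isomorphism onto $(\mathbb R^d)^{d+1}$. Hence each such form equals
$$\int K(x_0,\dots,x_d)\prod_jf_j(x_j)\,dx_0\cdots dx_d$$
for a bounded kernel $K$. These forms have the required continuity, because $f_{0,n}\otimes\dots\otimes f_{d,n}$ converges weak* and is supported in a fixed bounded set. Their uniform limit has it too. ∎

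## 7. Proofs of Theorems 1 and 3

We recall three elementary facts from [2, 3]. Let $m_R(\mathcal P)$ be the supremum of $|A|/R^d$ over measurable $A\subset[0,R]^d$ avoiding $\mathcal P$. If the members of $\mathcal P$ have diameter at most $b$, then
$$m(\mathcal P)\le m_R(\mathcal P)\le(1+b/R)^d\,m(\mathcal P). \tag{18}$$
The first inequality follows by tiling space with cubes. The second follows by repeating $A$ with any period larger than $R+b$. In particular, periodic sets approach $m(\mathcal P)$, and $m(\mathcal P)$ also bounds the upper Banach density of avoiding sets.

Intersecting one periodic avoiding set with a random translate of another, of the same period, gives
$$m(\mathcal P\cup\mathcal Q)\ge m(\mathcal P)\,m(\mathcal Q). \tag{19}$$

Finally, for bounded compactly supported $f\ge0$,
$$I_P(f,\dots,f)=0\ \Longrightarrow\ \text{the set of density points of }\{f>0\}\text{ avoids }P. \tag{20}$$
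Indeed, a copy $x_0+U_0P$ consisting of density points makes $\int\prod_jf(x+Up_j)\,dx$ positive at $U=U_0$, and this integral is continuous in $U$.

*Proof of Theorem 1.* The lower bound follows from (19) and scale invariance. For the upper bound we use induction on $k$, the case $k=1$ being trivial.

Take a sequence of scales whose successive ratios tend to infinity, normalised so that $t_1=1$. Let $\mathcal Q_n$ be the corresponding family $\bigcup_{i\ge2}t_i\mathcal P_i$. The diameters of its members tend to zero, and by induction $m(\mathcal Q_n)\to q:=\prod_{i\ge2}m(\mathcal P_i)$.

Fix $R$. Choose $A_n\subset[0,R]^d$ avoiding $\mathcal P_1\cup\mathcal Q_n$ with
$$|A_n|/R^d\ge m(\mathcal P_1\cup\mathcal Q_n)-1/n.$$
Pass to a subsequence that attains the upper limit of the right side and along which $1_{A_n}\to f$ weak*.

By (18) applied to $\mathcal Q_n$, the average of $f$ on every cube is at most $q$. So $f\le q$ a.e. By Proposition 11, $I_P(f,\dots,f)=0$ for all $P\in\mathcal P_1$. By (20), $|\{f>0\}|\le m_R(\mathcal P_1)R^d$. Therefore
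$$\limsup_n m(\mathcal P_1\cup\mathcal Q_n)\le R^{-d}\int f\le q\,m_R(\mathcal P_1).$$
Let $R\to\infty$ and use (18). ∎

*Proof of Theorem 3.* It suffices to find $k$ and $K$ such that $m(\{t_1P,\dots,t_kP\})\le\delta$ whenever all $t_i/t_{i+1}\ge K$. Indeed, a long enough sequence with ratios at least $2$ contains such a subsequence. The last assertion of the theorem then follows from the remark after (18).

For $d\ge3$, use Theorem 1 and $m(P)<1$. For $d=2$ we may assume that $P$ is a triangle $p$.

The density Hales–Jewett theorem [8, 13] gives $k$ such that every subset of $\{1,2,3\}^k$ of density at least $\delta/2$ contains a *combinatorial line*. This is a triple of words that agree outside a nonempty set $J$ of positions and are identically $1$, $2$, $3$, respectively, on $J$.

Suppose that $m(\{t_1P,\dots,t_kP\})>\delta$. Take a periodic Borel avoiding set $A$ of density greater than $\delta$. Let $F(y)$ be the density of the set
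$$\{z:z+yp_j\in A\text{ for }j=1,2,3\}.$$
Choose $z$ uniformly in a period square, and independently choose each $y_i$ uniformly on the circle of radius $t_i$. The set of words $a$ with $z+\sum_iy_ip_{a_i}\in A$ has expected density greater than $\delta$. It therefore contains a line with probability at least $\delta/2$. There are fewer than $4^k$ lines, so some nonempty $J$ satisfies
$$\mathbb E\,F\Big(\sum_{i\in J}y_i\Big)\ge4^{-k}\delta/2. \tag{21}$$

Rescale so that $t_{\min J}=1$. The sum in (21) is then $u+w$, where $u$ is uniform on $S^1$, $w$ is independent of $u$, and $|w|\le k/K$.

For a unit square $Q$, let $f_1=1_{A\cap Q}$. Let $f_2=f_3$ be the indicator of the part of $A$ in a concentric disc of sufficiently large fixed radius. Then $\Lambda^0_p(f)=0$. By Theorem 4, $\Lambda^w_p(f)\to0$ as $w\to0$, uniformly in $A$ and $Q$. Averaging over the squares of a tiling gives $\mathbb E_uF(u+w)\to0$, uniformly in $A$. This contradicts (21) once $K$ is large enough in terms of $P$ and $\delta$. ∎

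## 8. Proof of Theorem 2

We first forbid a whole interval $[1,L]$ of distances. Nearly extremal sets are then sparse packings of small balls. These balls can be moved slightly so as to destroy all copies of $tP$.

Let $v$ be the volume of a ball of diameter $1$. Let $\beta>0$ be the packing constant, that is, the limit as $R\to\infty$ of $R^{-d}$ times the largest size of a $1$-separated subset of $[0,R]^d$.

If $L\ge2$ and $A$ avoids the distances in $[1,L]$, then $|x-y|<1$ is an equivalence relation on $A$. Each class has volume at most $v$, by the isodiametric inequality. Points in different classes are more than $L$ apart. Hence
$$m([1,L])\le v\beta L^{-d}. \tag{22}$$

**A linear equation.** Write $P=\{p_1,\dots,p_n\}$. There is a set $\mathcal C$ of at most two nonzero coefficient vectors such that every labelled similar copy $(x_j)$ of $P$ satisfies
$$\sum_j a_jx_j=0\quad\text{for some }a\in\mathcal C. \tag{23}$$
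If $P$ is affinely dependent, take one real affine dependence. If $P$ is a planar triangle, take the complex vector $(p_2-p_3,\,p_3-p_1,\,p_1-p_2)$ and its conjugate.

**A colouring.** Tile $\mathbb R^d$ by a grid of half-open cubes whose diameter is less than every distance in $P$. Colour the cubes periodically with colours $1,\dots,N$, so that distinct cubes of the same colour are more than $\operatorname{diam}P$ apart. The points of every congruent copy of $P$ then receive distinct colours.

**Sets without solutions.** Let $\ell(x)$ be the first coordinate of $x$. Choose $\theta_1,\dots,\theta_N\in\mathbb R^d$ such that
$$\ell\Big(\sum_ja_j\theta_{\kappa(j)}\Big)\notin\mathbb Z$$
for every $a\in\mathcal C$ and every injection $\kappa:\{1,\dots,n\}\to\{1,\dots,N\}$. Almost every choice works, because each expression is a nonzero linear functional of $(\theta_1,\dots,\theta_N)$. Let $\gamma>0$ be the least distance of these finitely many numbers from $\mathbb Z$. Define the Bohr set
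$$\mathcal B=\{x:\operatorname{dist}(\ell(a_jx),\mathbb Z)<\gamma/n\text{ for all }a\in\mathcal C\text{ and all }j\}.$$
Then (23) has no solution with $x_j\in\theta_{\kappa(j)}+\mathcal B$ and $\kappa$ injective.

By total boundedness of the torus, finitely many translates of the Bohr set of half this width cover $\mathbb R^d$. The set $\mathcal B$ contains a ball of fixed radius about each point of that smaller set. Dilating all the sets $\theta_i+\mathcal B$ by one large factor, we obtain sets $C_1,\dots,C_N$ and a constant $b=b(P)$ with two properties:

- Equation (23) has no solution with $x_j\in C_{\kappa(j)}$ and $\kappa$ injective.
- For each $i$, every point of $\mathbb R^d$ is within distance $b$ of the centre of an open ball of diameter $1$ contained in $C_i$.

**The avoiding set.** Put $L'=L+2b+1$, and dilate the coloured grid by a large factor $t$. In each cube choose a largest $L'$-separated set of points at distance at least $L'$ from the boundary. Replace each point by a ball as above contained in $C_i$, where $i$ is the colour of the cube.

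The balls stay inside their cubes, so their union avoids $tP$. Points in different balls are more than $L$ apart, so the union also avoids $[1,L]$. Its density tends to $v\beta(L')^{-d}$ as $t\to\infty$. By (22), for every $D\subset[1,L]$,
$$\liminf_{t\to\infty}m(\{tP\}\cup D)\ge(L/L')^d\,m([1,L]). \tag{24}$$
Fix $L$ so large that $(L/L')^d>1-\varepsilon$.

**Reduction to finitely many distances.** Let $D_1\subset D_2\subset\cdots$ be finite subsets of $[1,L]$ with dense union. We claim that $m(D_i)\to m([1,L])$.

Fix $R$. Choose $A_i\subset[0,R]^d$ avoiding $D_i$ with $|A_i|/R^d\ge m(D_i)-1/i$, and let $f$ be a weak* subsequential limit of their indicators. Two-point counting forms pass to this limit, because the Fourier transform of spherical measure tends to zero at infinity, as in Lemma 5(c). So the two-point form of $f$ vanishes at every distance in $\bigcup D_i$. By continuity it vanishes at every distance in $[1,L]$.

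By (20), $\lim_i m(D_i)\le R^{-d}\int f\le m_R([1,L])$. Letting $R\to\infty$ proves the claim. Since $m([1,L])>0$, taking $D=D_i$ in (24) with $i$ large proves Theorem 2. ∎
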